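\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\Rf}{\mathcal R}
\newcommand{\n}{\mathbf n}
\newcommand{\ue}{\mathbf e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Stiffness and long range order]{Stiffness and long range order in the three dimensional XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the nearest neighbor XY model on $\Z^3$, the helicity modulus (the superfluid density) is shown to set in at the same temperature as long range order. It vanishes for all $\beta<\beta_c$ and is positive for all $\beta>\beta_c$. At the same point the free energy of a vortex loop of side $\ell$ passes from order $\ell$ to order $\ell\log\ell$. Exponential decay of correlations is not known throughout $\beta<\beta_c$, and is not used. The proof rests on two correlation inequalities. One bounds the current-current correlation, summed over a plane, by a single two point function. The other is a differential inequality which shows that for $\beta<\beta_c$ the two point function is summable along a line.
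\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the early theories of liquid helium, the ordered phase of a system with a $U(1)$ symmetry has been described in two ways. One refers to the long range order of the phase, which for a Bose gas is Bose-Einstein condensation. The other refers to the free energy cost of a twist of the phase. Its coefficient is the superfluid density or, in the terms of Fisher-Barber-Jasnow~\cite{FBJ73}, the helicity modulus.

The two notions are not equivalent in general. The planar XY model is stiff at low temperatures~\cite{FS81,Cha98}, yet it has no long range order. In three dimensions the two are expected to appear together, and the helicity modulus is routinely used to locate the critical point in simulations. For Bose gases the relation between superfluidity and condensation is a well known unresolved issue (cf.~\cite{LSY02}). The classical XY model on $\Z^3$ is the simplest system in which the question can be posed, and to our knowledge it has remained open there as well.

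That order produces stiffness has been understood since Josephson~\cite{Jos66}. The difficulty lies in the converse. For the Ising model, where the cost of a twist is the surface tension, the corresponding equivalence was proved by Bricmont-Lebowitz-Pfister~\cite{BLP80} and Lebowitz-Pfister~\cite{LP81}. The finer statement that in three dimensions its disorder loops obey a perimeter law at all $\beta<\beta_c$ was proved by Aizenman~\cite{Aiz25}, using the exponential decay established in~\cite{ABF87}.

For the XY model much is known in the regime of exponential decay~\cite{Lie80,Riv80,DL26}. However, whether that regime extends up to the onset of order on $\Z^3$ is an open problem (cf.~\cite{DL26}). Without it one is left with the infrared bound~\cite{FSS76}, by which the two point function decays at least as $|x|^{-1}$. The Gaussian inequality then bounds the current-current correlation by $|x|^{-2}$. That is not summable. It is even larger than the $|x|^{-3}$ tail which spin wave theory predicts for the stiff phase.

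Here we prove that the two thresholds coincide. The argument has three ingredients:
\begin{enumerate}
\item[(a)] The absolute value of the current-current correlation, summed over an entire plane at distance $t$, is bounded by one two point function at distance $2t$ (Theorem~\ref{thm:fold}).
\item[(b)] The $\beta$-derivative of the two point function is bounded below by a Dirichlet form of its square root (Theorem~\ref{thm:diff}). Together with Hardy's inequality this improves on the infrared bound by just enough to make the bound in (a) summable in $t$, for all $\beta<\beta_c$.
\item[(c)] A comparison of the currents which run along a symmetry plane with those which cross it (Lemma~\ref{lem:tangent}) carries the conclusion from infinite volume to the torus, where the helicity modulus is defined.
\end{enumerate}

The model and the results are stated in the next two sections. The inequalities are derived in Sections~\ref{sec:dup} and~\ref{sec:fold}, and applied in Sections~\ref{sec:decay}--\ref{sec:helicity}. The Appendix contains derivations of some known facts in the form in which they are used.

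It should be stressed that the point $\beta=\beta_c$ itself is not covered, and that we do not prove exponential decay for $\beta<\beta_c$.

\section{The XY model}\label{sec:model}

\subsection{Twists and currents}

Let $(\V,\E)$ be a finite graph, with a spin $\theta_x\in\R/2\pi\Z$ at each site. For an oriented edge $e=(x,y)$ we write
\[
d\theta_e=\theta_y-\theta_x,\qquad j_e=\sin d\theta_e ,
\]
and refer to $j_e$ as the \emph{current} over $e$. Sums over edges count each edge once, with a fixed orientation. A \emph{twist} is a real function $a$ on the edges which changes sign with the orientation. At inverse temperature $\beta>0$, its partition function and its free energy are
\begin{equation}\label{Z}
Z(a)=\int \exp\Big(\beta\sum_{e}\cos(d\theta_e-a_e)\Big)\prod_{x}\frac{d\theta_x}{2\pi},
\qquad F(a)=-\log\frac{Z(a)}{Z(0)} .
\end{equation}
The Gibbs state at $a=0$ is denoted $\av{\cdot}$, and its two point function is
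\[
G(x,y)=\av{\cos(\theta_x-\theta_y)} .
\]

The Fourier coefficients of $\exp(\beta\cos\theta)$ are positive, and hence $F(a)\ge0$. A change of variables shows that $F(a+dh)=F(a)$ for any $h:\V\to\R$. The Hessian of $F$ at $a=0$ is
\begin{equation}\label{Q}
Q(a,a')=\beta\sum_e\av{\cos d\theta_e}\,a_ea'_e-\beta^2\sum_{e,e'}\av{j_ej_{e'}}\,a_ea'_{e'} ,
\end{equation}
and it therefore satisfies
\begin{equation}\label{Qprop}
0\le Q(a,a)\le\beta\sum_e a_e^2,\qquad Q(a,dh)=0 .
\end{equation}
In the Fourier expansion of the model, $Q$ is the covariance of the dual integer valued flow (cf.~\cite{EL23b}).

\subsection{The infinite volume limit}

We work in the boxes $\Lambda_n=(-n,n]^3\cap\Z^3$ with free boundary conditions, and on the tori $\T_L=(\Z/L\Z)^3$ with $L$ even. The unit vectors are $\ue_1,\ue_2,\ue_3$, and $|x|$ is the $\ell^1$ norm. Sites are often written as $x=(t,y)$ with $y=(y_2,y_3)$. The following facts are standard.

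\begin{enumerate}
\item[i)] \emph{Ginibre's inequality}~\cite{Gin70}. For $m\in\Z^\V$, the expectation $\av{\cos(m\cdot\theta)}$ is non-decreasing in each of the (non-negative) edge couplings. Hence the free states converge as the domain increases to $\Z^3$, and the limit has the symmetries of the lattice. Its two point function is denoted $G_\beta(x)=G_\beta(0,x)$, and that of $\T_L$ is denoted $G_{L,\beta}(x)$.

\item[ii)] \emph{Reflection positivity and the infrared bound}~\cite{FSS76,FILS78}. Let $\Rf$ be a reflection of $\T_L$ in a pair of opposite coordinate planes, through sites or through mid-edges. Then $\av{\overline B\,(B\circ\Rf)}\ge0$ for any function $B$ of the spins in one closed half of the torus. For non-zero momenta $k$,
\begin{equation}\label{IR}
0\le\widehat G_{L,\beta}(k):=\sum_xG_{L,\beta}(x)\cos(k\cdot x)\le\frac1{\beta\sum_i(1-\cos k_i)} .
\end{equation}

\item[iii)] \emph{The Messager--Miracle-Sol\'e inequalities} (\cite{MM77,Sch77,EL23a}, and Appendix~\ref{app:MMS}). The sequence $G_\beta(n\ue_1)$, $n\ge0$, is non-increasing, and
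\begin{equation}\label{MMS}
G_\beta(|x|\,\ue_1)\le G_\beta(x)\le G_\beta(\|x\|_\infty\,\ue_1),\qquad G_{L,\beta}((t,y))\le G_{L,\beta}(t\ue_1).
\end{equation}
\end{enumerate}

The long range order parameter and the critical point are
\begin{equation}
M(\beta)^2=\lim_{|x|\to\infty}G_\beta(x)=\inf_xG_\beta(x),\qquad \beta_c=\inf\{\beta: M(\beta)>0\}.
\end{equation}
It is known that $0<\beta_c<\infty$ \cite{FSS76}, and that $\beta_c$ is also the threshold for spontaneous magnetization~\cite{BFL77,MMP78,FP83}.

\section{The main results}

Let $\tau$ be the twist on $\T_L$ which equals $1$ on the edges $(x,x+\ue_1)$ and $0$ on the edges in the other directions. The free energy of a twist of the torus by the angle $\varphi$, and the \emph{helicity modulus}, are
\begin{equation}\label{Ups}
F_L(\varphi)=F\Big(\frac\varphi L\,\tau\Big),\qquad \Upsilon_L=\frac{F_L''(0)}{L}=\frac{Q(\tau,\tau)}{L^3}.
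\end{equation}
(A factor $\beta$ is absorbed here in $\Upsilon_L$.) Equivalently, $L\Upsilon_L$ is the variance of the winding number of the dual flow in the first direction.

\begin{theorem}\label{thm:main}
For the nearest neighbor XY model in three dimensions, and any $\varphi\in(0,\pi]$:
\begin{align}
\beta<\beta_c\quad&\Longrightarrow\quad \lim_{L\to\infty}\Upsilon_L=\lim_{L\to\infty}\frac{F_L(\varphi)}L=0,\label{main-sub}\\
\beta>\beta_c\quad&\Longrightarrow\quad \liminf_{L\to\infty}\Upsilon_L\ \ge\ \liminf_{L\to\infty}\frac{2F_L(\varphi)}{\varphi^2L}\ >\ 0 .\label{main-super}
\end{align}
\end{theorem}

The same transition is seen in local twists. For a finite $A\subset\Z^2$, let $\ind_A$ be the indicator of the edges $((0,y),(1,y))$ with $y\in A$, and let $|\partial A|$ be the number of edges of $\Z^2$ which join $A$ to its complement. The twist $\varphi\ind_A$ inserts a vortex loop of flux $\varphi$ along the boundary of $A$. The expectation of this disorder operator is
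\begin{equation}
W_\beta(A,\varphi)=\lim_{n\to\infty}\frac{Z_{\Lambda_n}(\varphi\ind_A)}{Z_{\Lambda_n}(0)} .
\end{equation}
The limit exists since the ratio is the expectation of a continuous local function. Under duality, $W_\beta$ is the Wilson loop of a lattice gauge model with gauge group $\Z$.

\begin{theorem}\label{thm:loops}
There is an absolute constant $C$ such that for all $\beta<\beta_c$, all finite $A$, and all $\varphi$,
\begin{equation}\label{perimeter}
W_\beta(A,\varphi)\ge\exp\Big(-\frac{C\varphi^2}{\beta_c-\beta}\,|\partial A|\Big).
\end{equation}
In contrast, for $\beta>\beta_c$ and $\varphi\in(0,\pi]$ there are $0<c_1<c_2<\infty$ such that the squares $A_\ell=\{1,\dots,\ell\}^2$, $\ell\ge2$, satisfy
\begin{equation}\label{llogl}
\exp(-c_2\,\ell\log\ell)\le W_\beta(A_\ell,\varphi)\le\exp(-c_1\,\ell\log\ell).
\end{equation}
\end{theorem}

This pair of laws was observed numerically, in a quantum model of the same universality class, in~\cite{WCM21}. The main content of the two theorems is in \eqref{main-sub} and \eqref{perimeter}. The statements for $\beta>\beta_c$ follow by an adaptation of the argument of~\cite{LP81}, and are included so that both sides of the transition are proved under the same definitions.

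The estimate on the spin correlations which drives both results is the following. The infrared bound alone allows this sum to diverge logarithmically.

\begin{theorem}\label{thm:sum}
There is an absolute constant $C$ such that for all $\beta<\beta_c$
\begin{equation}
\sum_{n\ge1}G_\beta(n\ue_1)\le\frac C{\beta_c-\beta}.
\end{equation}
\end{theorem}

Throughout, $c$ and $C$ denote positive constants whose values may change from line to line.

\section{The duplicated system}\label{sec:dup}

Ginibre's method~\cite{Gin70} is to write two copies of the spins as $\alpha+\gamma$ and $\alpha-\gamma$. If $\alpha_x$ and $\gamma_x$ are independent and uniform on the circle, then so are $\alpha_x+\gamma_x$ and $\alpha_x-\gamma_x$. In the new variables the product of the Gibbs factors is a positive semidefinite kernel. The inequalities of this section are applications of the Cauchy-Schwarz inequality to such kernels. They hold on any finite graph.

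\subsection{Comparison of two states}

Let $J_e\ge J'_e\ge0$ be two sets of couplings, and let $\av{\cdot}_{J,a}$ denote the state with Gibbs factor $\exp\sum_eJ_e\cos(d\theta_e-a_e)$. For $m:\E\to\Z$ set
\begin{gather*}
g(m)=\av{\cos(m\cdot d\theta)}_{J,0},\qquad g'(m)=\av{\cos(m\cdot(d\theta-a))}_{J',a},\\
\Delta(m)=g(m)-g'(m).
\end{gather*}
The next lemma is a version of the inequalities of Messager, Miracle-Sol\'e and Pfister~\cite{MMP78}; see also~\cite{BFL77} and, for Ising spins,~\cite{Leb77}.

\begin{lemma}\label{lem:compare}
For all $m,m':\E\to\Z$ one has $\Delta(m)\ge0$, and
\begin{equation}\label{compare}
\big[g(m)g'(m')-g(m')g'(m)\big]^2\le\Delta(m-m')\,\Delta(m+m').
\end{equation}
\end{lemma}

\begin{proof}
In the product of the two states write $\theta=\alpha-\gamma$ and $\theta'=\alpha+\gamma$. With $U=d\alpha-a/2$ and $V=d\gamma-a/2$ we have $d\theta=U-V$ and $d\theta'-a=U+V$. The joint Gibbs factor is
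\[
\exp\sum_e\big[(J_e+J'_e)\cos U_e\cos V_e+(J_e-J'_e)\sin U_e\sin V_e\big].
\]
Its power series shows that $(f_1,f_2):=\mathbb E[f_1(\alpha)f_2(\gamma)]$ is a symmetric positive semidefinite form on real functions. Let $s_m(\alpha)=\sin(m\cdot U)$. The addition formulas give
\[
\Delta(m)=2(s_m,s_m),\qquad g(m)g'(m')-g(m')g'(m)=2(s_{m+m'},s_{m-m'}),
\]
and both claims follow.
\end{proof}

\begin{corollary}\label{cor:path}
Let $x_0,\dots,x_k$ be a path with edges $e_1,\dots,e_k$, and let $m_i:\E\to\Z$ be the signed indicator of its first $i$ steps. If $g(m_i)=\av{\cos(\theta_{x_i}-\theta_{x_0})}_{J,0}\ge\mu>0$ for all $i$, then
\begin{equation}\label{path}
1-\frac{g'(m_k)}{g(m_k)}\le\frac1{\mu^2}\sum_{i=1}^k\sqrt{2\Delta(e_i)} .
\end{equation}
\end{corollary}

\begin{proof}
The ratio $g'(m_i)/g(m_i)$ equals $1$ at $i=0$. By \eqref{compare} and the bound $\Delta\le2$, it changes at the $i$-th step by at most $\mu^{-2}\sqrt{2\Delta(e_i)}$.
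\end{proof}

\subsection{Finite and infinitesimal twists}

The following is the XY counterpart of an inequality of Regev and Stephens-Davidowitz~\cite{RS17} for Gaussian sums over lattices, and the proof follows theirs.

\begin{lemma}\label{lem:quad}
For every twist $a$, $\ F(a)\le\frac12Q(a,a)$.
\end{lemma}

\begin{proof}
In the variables $\alpha\pm\gamma$,
\[
Z(a+a')Z(a-a')=\iint\exp\Big(2\beta\sum_e\cos(d\alpha_e-a_e)\cos(d\gamma_e-a'_e)\Big),
\]
which is a positive semidefinite kernel in $(a,a')$. The Cauchy-Schwarz inequality for the pair $(a,0)$ reads $Z(a)^4\le Z(2a)Z(0)^3$, that is, $F(2a)\le4F(a)$. Hence $F(a)\le4^kF(2^{-k}a)$, which tends to $\frac12Q(a,a)$ as $k\to\infty$.
\end{proof}

\subsection{A differential inequality}

\begin{theorem}\label{thm:diff}
On any finite graph, for any two sites $o$ and $z$,
\begin{equation}\label{diff}
\frac{\partial}{\partial\beta}G(o,z)\ \ge\ \frac12\sum_{(x,y)\in\E}\Big(\sqrt{G(o,x)G(y,z)}-\sqrt{G(o,y)G(x,z)}\Big)^2 .
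\end{equation}
\end{theorem}

\begin{proof}
For $\n:\E\to\Z_+$ and $p\in\Z^\V$ let
\[
v_p(\n)=\int\cos(p\cdot\alpha)\prod_e(\cos d\alpha_e)^{n_e}\prod_x\frac{d\alpha_x}{2\pi}.
\]
Writing the cosines as sums of exponentials shows that $v_p(\n)\ge0$. Regard $v_p$ as a vector in the $\ell^2$ space with weights $Z(0)^{-2}\prod_e(2\beta)^{n_e}/n_e!$. The expansion of the duplicated Gibbs factor $\exp(2\beta\sum_e\cos d\alpha_e\cos d\gamma_e)$ gives
\begin{equation}\label{gram}
\av{\exp(im\cdot\theta)}\,\av{\exp(im'\cdot\theta)}=(v_{m+m'},v_{m-m'}),\qquad m,m'\in\Z^\V .
\end{equation}

Fix an edge $(x,y)$, and let $v_1,v_2,v_3$ be the vectors which correspond to
\begin{gather*}
p_1=\delta_o-\delta_z+\delta_x-\delta_y,\qquad p_2=\delta_o-\delta_z-\delta_x+\delta_y,\\
p_3=\delta_o+\delta_z-\delta_x-\delta_y .
\end{gather*}
Abbreviate $P=G(o,y)G(x,z)$ and $P'=G(o,x)G(y,z)$. By \eqref{gram}, $(v_1,v_3)=P$, $(v_2,v_3)=P'$, and
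\begin{align*}
\|v_1-v_2\|^2&=\av{\cos(p_1\cdot\theta)}+\av{\cos(p_2\cdot\theta)}-2G(o,z)G(x,y)\\
&=2\operatorname{Cov}\big(\cos(\theta_o-\theta_z),\cos(\theta_x-\theta_y)\big).
\end{align*}

We next bound $\|v_3\|$. Since $\prod_e(\cos d\alpha_e)^{n_e}$ is invariant under uniform rotations, only Fourier modes of total charge zero contribute to the following integral, and one finds
\[
v_1(\n)+v_2(\n)-v_3(\n)=8\int\cos\alpha_o\cos\alpha_z\sin\alpha_x\sin\alpha_y\prod_e(\cos d\alpha_e)^{n_e}.
\]
The integrand is a polynomial with non-negative coefficients in the variables $\cos\alpha_u$ and $\sin\alpha_u$, so the integral is non-negative. Taking the inner product with $v_3\ge0$ we get
\[
\|v_3\|^2\le P+P' .
\]
(This is the Gaussian inequality for the plane rotator, cf.~\cite{Bri77,Dun79,Riv80}.)

By the Cauchy-Schwarz inequality,
\[
(P-P')^2=(v_1-v_2,v_3)^2\le\|v_1-v_2\|^2\,(P+P').
\]
Since $P+P'\le(\sqrt P+\sqrt{P'})^2$, it follows that $\|v_1-v_2\|^2\ge(\sqrt P-\sqrt{P'})^2$. The derivative in \eqref{diff} is the sum of the above covariances over all edges.
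\end{proof}

\section{The folded system}\label{sec:fold}

\subsection{Folding along a symmetry plane}

Under a reflection symmetry, the two halves of a single system can take the place of the two copies. This is the device of Messager--Miracle-Sol\'e~\cite{MM77} and Schrader~\cite{Sch77}. It was formulated in terms of folded currents in~\cite{EL23a} for the XY model, and in~\cite{Aiz25} for the Ising model, where it is also applied to the cost of antisymmetric boundary conditions. Here it is combined with the Ward identity for the \emph{relative} rotation of the two halves.

\begin{definition}
An \emph{edge reflection} of a finite graph is an automorphism $\Rf$ of order two, together with a partition $\V=\V_+\sqcup\Rf\V_+$, such that every edge between the two parts has the form $f_u=(\Rf u,u)$ with $u\in\V_+$. These edges, with this orientation, are called \emph{crossing edges}.
\end{definition}

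The map $x_i\mapsto1-x_i$ is an edge reflection of $\Lambda_n$ and of $\T_L$. On the torus the crossing edges form two planes.

For $u,v\in\V_+$ write
\begin{gather*}
\theta_u=\alpha_u+\gamma_u,\qquad\theta_{\Rf u}=\alpha_u-\gamma_u,\\
X_u=\cos\gamma_u,\qquad Y_u=\sin\gamma_u,\qquad c_{uv}=\cos(\alpha_u-\alpha_v).
\end{gather*}
An edge $(u,v)$ of $\V_+$ and its mirror image together contribute $2\beta c_{uv}(X_uX_v+Y_uY_v)$ to the exponent of the Gibbs factor. A crossing edge contributes $\beta\cos2\gamma_u=2\beta X_u^2-\beta$. Up to a constant, the Gibbs factor is therefore
\begin{equation}\label{folded}
\exp\Big(2\beta\sum_{b\in\mathcal B}b\Big)=\sum_{\n:\mathcal B\to\Z_+}\ \prod_{b\in\mathcal B}\frac{(2\beta\,b)^{n_b}}{n_b!},
\end{equation}
where $\mathcal B$ consists of the functions $c_{uv}X_uX_v$ and $c_{uv}Y_uY_v$ for each edge of $\V_+$, and $X_u^2$ for each crossing edge.

By a \emph{monomial} we mean a product of factors $c_{uv}$, $X_u$ and $Y_u$. Let $I(P)$ be the integral of $P$ over independent uniform $\alpha_u,\gamma_u$. As before, $I(P)\ge0$ for every monomial, and thus by \eqref{folded}
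\begin{equation}\label{pos}
\av P\ge0\qquad\text{for every monomial }P .
\end{equation}
For a crossing edge $f_u$, and an edge $e=(x,y)$ of $\V_+$,
\begin{equation}\label{currents}
j_{f_u}=2X_uY_u,\qquad j_e-j_{\Rf e}=2c_{xy}(X_xY_y-Y_xX_y).
\end{equation}
For any $x,y\in\V_+$, by the reflection symmetry,
\begin{equation}\label{Gfold}
G(x,y)=\av{c_{xy}\cos(\gamma_x-\gamma_y)},\qquad G(x,\Rf y)=\av{c_{xy}\cos(\gamma_x+\gamma_y)} .
\end{equation}

\subsection{A bound on the current correlations}

\begin{theorem}\label{thm:fold}
In a graph with an edge reflection, $\av{j_fj_{f'}}\ge0$ for any two crossing edges. Furthermore, for every edge $e=(x,y)$ with $x,y\in\V_+$,
\begin{equation}\label{foldbound}
\beta\sum_{f\text{ crossing}}\big|\av{j_e\,j_f}\big|\ \le\ G(x,\Rf y).
\end{equation}
\end{theorem}

\begin{proof}
The first statement follows from \eqref{pos} and \eqref{currents}. For the second, let
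\[
T=2c_{xy}(X_xY_y+Y_xX_y)=2c_{xy}\sin(\gamma_x+\gamma_y).
\]
Both $T+(j_e-j_{\Rf e})$ and $T-(j_e-j_{\Rf e})$ are positive multiples of monomials, and so is $j_f$. Since $j_f$ is odd under the reflection, \eqref{pos} gives
\begin{equation}\label{dominate}
2\,|\av{j_ej_f}|=|\av{(j_e-j_{\Rf e})j_f}|\le\av{Tj_f}.
\end{equation}
The sum of the right side over $f$ can be computed exactly. Let $D=\sum_{u\in\V_+}\partial/\partial\gamma_u$. In the exponent of the Gibbs factor, only the terms $\beta\cos2\gamma_u$ of the crossing edges are not annihilated by $D$, and $D\cos2\gamma_u=-2j_{f_u}$. Integrating by parts and using \eqref{Gfold},
\[
2\beta\sum_f\av{Tj_f}=\av{DT}=4\av{c_{xy}\cos(\gamma_x+\gamma_y)}=4G(x,\Rf y).
\]
With \eqref{dominate} this proves \eqref{foldbound}.
\end{proof}

\subsection{Currents along the symmetry plane}

\begin{lemma}\label{lem:tangent}
Consider an edge reflection of a graph of degree at most six. Let $e,e'$ be edges of $\V_+$ all of whose endpoints belong to crossing edges. Then
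\begin{equation}
\big|\av{(j_e-j_{\Rf e})(j_{e'}-j_{\Rf e'})}\big|\le C(\beta)\sum_{u\in e,\ v\in e'}\av{j_{f_u}j_{f_v}},
\end{equation}
with a constant which depends only on $\beta$.
\end{lemma}

\begin{proof}
We first record two estimates for a monomial $P$. Set $\kappa=1+4\beta^2$.

1) Multiplying $P$ by $X_u^2$ or by $Y_u^2$ does not increase $I(P)$, since $X_u^2+Y_u^2=1$. Neither does multiplying it by $c_{uv}^2$. Indeed, by rotation invariance one may fix $\alpha_u=0$, and then $(1-c_{uv}^2)P=P\sin^2\alpha_v$ is a polynomial with non-negative coefficients in sines and cosines. Hence $\av{Pb^2}\le\av P$ for each $b\in\mathcal B$.

In the expansion of $\av P$ by \eqref{folded}, inserting the factor $n_b$ produces $2\beta\av{Pb}$, and inserting $n_b(n_b-1)$ produces $4\beta^2\av{Pb^2}$. Since $n_b\le1+n_b(n_b-1)$,
\begin{equation}\label{remove}
2\beta\av{Pb}\le\kappa\av P .
\end{equation}

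2) For integers $i,k\ge0$, the integrals over the circle satisfy
\[
\int\cos^{i+2}\sin^k=\frac{i+1}{i+k+2}\int\cos^i\sin^k\ \ge\ \frac1{k+2}\int\cos^i\sin^k .
\]
Let $k$ be the degree of $Y_u$ in $P$. In the term $\n$ of the expansion of $\av P$, the degree of $Y_u$ is $k$ plus a sum of at most six of the $n_b$. Applying the last bound term by term, and then \eqref{remove} to $PX_u^2$, we get
\begin{equation}\label{insert}
\av P\le(k+2+6\kappa)\av{PX_u^2}.
\end{equation}

Now let $x,y$ be the endpoints of $e$, in either order, and let $P$ be a monomial of degree at most one in $Y_y$. By \eqref{insert}, and then \eqref{remove} with $b=c_{xy}X_xX_y$,
\[
\av{c_{xy}X_xY_y\,P}\le C\av{c_{xy}X_xY_yX_y^2\,P}=C\av{b\,X_yY_y\,P}\le C'\av{j_{f_y}P}.
\]
The same holds for $e'$. Expand $(j_e-j_{\Rf e})(j_{e'}-j_{\Rf e'})$ into four terms by \eqref{currents}, and apply this bound twice to each.
\end{proof}

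\section{Improved decay below $\beta_c$}\label{sec:decay}

For $r\ge1$ let
\[
w_r(x)=\exp(-|x|/r),\qquad\chi_r(\beta)=\sum_{x\in\Z^3}G_\beta(x)\,w_r(x).
\]
We use the infrared bound in the form (Lemma~\ref{lem:bc})
\begin{equation}\label{chi}
\chi_r(\beta)\le Cr^2\qquad\text{for all }r\ge1,\ \beta<\beta_c .
\end{equation}
We also use Hardy's inequality on $\Z^3$ (see e.g.~\cite{RS09}): for all $v\in\ell^2(\Z^3)$,
\begin{equation}\label{hardy}
\sum_x\frac{v(x)^2}{1+|x|^2}\le C\sum_{(x,y)}\big(v(x)-v(y)\big)^2 ,
\end{equation}
where the last sum is over the edges. In this section all constants are absolute.

\begin{lemma}\label{lem:logder}
For each $r\ge1$ and almost every $\beta<\beta_c$,
\begin{equation}\label{logder}
\frac{d}{d\beta}\log\chi_r\ \ge\ c\sum_x\frac{G_\beta(x)\,w_r(x)}{1+|x|^2}-C .
\end{equation}
\end{lemma}

\begin{proof}
Write $G=G_\beta$ and $w=w_r$. Integrate \eqref{diff} over an interval of $\beta$, pass to the infinite volume limit by Fatou's lemma, and sum against $w(z)$. The function $\chi_r$ is monotone, and hence differentiable almost everywhere. We find that for almost every $\beta$
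\begin{align}
\chi_r'&\ge\frac12\sum_{(x,y)}\sum_zw(z)\Big(\sqrt{G(x)G(z-y)}-\sqrt{G(y)G(z-x)}\Big)^2\notag\\
&\ge\frac12\sum_{(x,y)}\Big(\sqrt{G(x)\psi(y)}-\sqrt{G(y)\psi(x)}\Big)^2,\label{averaged}
\end{align}
where
\[
\psi(y)=\sum_zw(z)G(z-y)=\sum_uG(u)\,w(u+y).
\]
The second step is the triangle inequality in $\ell^2(w)$.

Observe that $\psi(y)\ge\chi_r\,w(y)$, and that across an edge each of $w$ and $\psi$ changes by a factor of at most $\exp(1/r)$. Let $v=\sqrt{Gw}$. The summand in \eqref{averaged} equals
\[
\frac{\psi(y)}{w(x)}\big(v(x)-\lambda v(y)\big)^2,\qquad\lambda=\sqrt{\frac{\psi(x)w(x)}{\psi(y)w(y)}} .
\]
Here $\psi(y)/w(x)\ge\chi_r/3$ and $|\lambda-1|\le2/r$. The summand is therefore at least
\[
\frac{\chi_r}3\Big[\frac12\big(v(x)-v(y)\big)^2-\frac4{r^2}\,v(y)^2\Big].
\]
Sum over the edges. The first term is bounded below by \eqref{hardy}. The second contributes a bounded amount, since $\sum_yv(y)^2=\chi_r\le Cr^2$.
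\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Set
\[
s_k=4^{-k}\chi_{2^k},\qquad S_k=\sum_{i=0}^{k-1}s_i .
\]
These are non-decreasing in $\beta$, and by \eqref{chi} $s_k\le C$ for $\beta<\beta_c$. For $i<k$ we have $w_{2^i}\le w_{2^k}\,w_{2^{i+1}}$. Since $\sum_{i\ge0}4^{-i}w_{2^{i+1}}(x)\le C/(1+|x|^2)$, it follows that
\[
S_k\le C\sum_x\frac{G_\beta(x)\,w_{2^k}(x)}{1+|x|^2}.
\]
Lemma~\ref{lem:logder} thus gives $s_k'\ge s_k(cS_k-C)$ almost everywhere. We sum this over $k<n$, using
\[
\sum_{k<n}s_kS_k=\frac12\Big(S_n^2-\sum_{k<n}s_k^2\Big)\ge\frac12S_n^2-CS_n .
\]
The result is a closed inequality, with constants which do not depend on $n$:
\begin{equation}\label{riccati}
S_n'\ge c_0S_n^2-C_0S_n\qquad\text{for almost every }\beta<\beta_c .
\end{equation}

Suppose that $S_n(\beta)\ge2C_0/c_0$. By monotonicity this persists on $[\beta,\beta_c)$, where \eqref{riccati} implies $(-1/S_n)'\ge c_0/2$ almost everywhere. The increment of a non-decreasing function is at least the integral of its derivative, and so $1/S_n(\beta)\ge c_0(\beta_c-\beta)/2$. Whether or not the supposition holds, $S_n(\beta)\le C/(\beta_c-\beta)$, uniformly in $n$.

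Finally, by \eqref{MMS} $G_\beta(x)\ge G_\beta(2^k\ue_1)$ for $|x|\le2^k$, and hence $s_k\ge c\,2^kG_\beta(2^k\ue_1)$. Therefore
\[
\sum_{n\ge1}G_\beta(n\ue_1)\le\sum_{k\ge0}2^kG_\beta(2^k\ue_1)\le C\sum_{k\ge0}s_k\le\frac C{\beta_c-\beta}.\qedhere
\]
\end{proof}

\section{Vortex loops, and twists of the ordered phase}\label{sec:loops}

\subsection{The perimeter law}

\begin{proof}[Proof of \eqref{perimeter}]
Take $n$ large, and use the edge reflection $t\mapsto1-t$ of $\Lambda_n$, with $\V_+=\{t\ge1\}$. The twist $\ind_A$ is supported on crossing edges.

Let $h$ be the indicator of the half cylinder $\{(t,y):t\ge1,\ y\in A\}$. Then $dh=\ind_A+a$, where $a=\pm1$ on the edges which pierce the side wall of the half cylinder, and $a=0$ elsewhere. By \eqref{Qprop} and \eqref{Q},
\[
Q(\ind_A,\ind_A)=-Q(\ind_A,a)\le\beta^2\sum_{e\in\text{wall}}\ \sum_{f\text{ crossing}}|\av{j_ej_f}| .
\]
There are $|\partial A|$ wall edges at each height $t\ge1$. Theorem~\ref{thm:fold}, Ginibre's inequality and \eqref{MMS} give
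\[
Q(\ind_A,\ind_A)\le\beta\,|\partial A|\sum_{t\ge1}G_\beta\big((2t-1)\ue_1\big).
\]
The claim follows from Theorem~\ref{thm:sum} and Lemma~\ref{lem:quad}.
\end{proof}

\subsection{The ordered phase}

As in~\cite{LP81}, we bound the $\beta$-derivative of the free energy. In the notation of Lemma~\ref{lem:compare}, with $J=J'\equiv\beta$,
\begin{equation}\label{dF}
\frac\partial{\partial\beta}F(a)=\sum_e\Delta(e),
\end{equation}
and all the terms are non-negative. Let $\Gamma$ be a simple closed path $x_0,\dots,x_k=x_0$ along which $a$ sums to $\pm\varphi$, and suppose that $G(x_0,x_i)\ge\mu$ for all $i$. In Corollary~\ref{cor:path} we then have $g(m_k)=1$ and $g'(m_k)=\cos\varphi$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{cycle}
\sum_{e\in\Gamma}\Delta(e)\ge\frac{\mu^4(1-\cos\varphi)^2}{2k}.
\end{equation}
Given $\beta>\beta_c$, fix $\beta_0\in(\beta_c,\beta)$ and let $\mu=M(\beta_0)^2/2$.

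\begin{proof}[Proof of \eqref{main-super}]
By Lemma~\ref{lem:bc} and monotonicity, for large $L$ we have $G_{L,\beta'}(t\ue_1)\ge\mu$ for all $t$ and all $\beta'\ge\beta_0$. Apply \eqref{cycle} to the $L^2$ straight closed paths in the direction $\ue_1$, and integrate \eqref{dF} over $[\beta_0,\beta]$. Since $F\ge0$ at $\beta_0$,
\[
F_L(\varphi)\ge\tfrac12(\beta-\beta_0)\,\mu^4(1-\cos\varphi)^2\,L .
\]
By Lemma~\ref{lem:quad}, $F_L(\varphi)\le\frac12\varphi^2L\,\Upsilon_L$, which is the other inequality in \eqref{main-super}.
\end{proof}

\begin{proof}[Proof of \eqref{llogl}]
For $1\le r,s\le\ell$, let $\Gamma_{r,s}$ be the boundary of the square $[1-r,r]^2\times\{s\}$. These paths are edge disjoint. The length of $\Gamma_{r,s}$ is $4(2r-1)$, and it contains exactly one edge of the support of $\ind_{A_\ell}$. For $n$ large enough, the two point function of $\Lambda_n$ at $\beta_0$ is at least $\mu$ between any two sites of these paths. Hence, as above,
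\[
-\log W_\beta(A_\ell,\varphi)\ge c\,\ell\sum_{r=1}^\ell\frac1r\ge c\,\ell\log\ell .
\]

The opposite bound is the usual spin wave estimate. For $y\in A_\ell$ let $\rho(y)\ge1$ be its distance from the complement of $A_\ell$. Set $h(t,y)=(1-t/\rho(y))_+$ for $t\ge1$ and $y\in A_\ell$, and $h=0$ elsewhere. On the edges which touch the column over $y$, the twist $\ind_{A_\ell}-dh$ is bounded by $C/\rho(y)$, and it is non-zero on at most $C\rho(y)$ of them. It vanishes on all remaining edges. By \eqref{Qprop},
\[
Q(\ind_{A_\ell},\ind_{A_\ell})\le C\beta\sum_{y\in A_\ell}\frac1{\rho(y)}\le C\beta\,\ell\log\ell ,
\]
and Lemma~\ref{lem:quad} completes the proof.
\end{proof}

The plaquettes $\Gamma_{1,s}$ alone give $W_\beta(A_\ell,\varphi)\le\exp(-c\ell)$ at every $\beta>0$, for $\varphi\in(0,\pi]$. Thus the order of the exponent in \eqref{perimeter} is exact.

\section{Vanishing of the helicity modulus}\label{sec:helicity}

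It remains to prove \eqref{main-sub}. Let $e(t,y)$ be the edge from $(t,y)$ to $(t+1,y)$ in $\T_L$, with coordinates taken in $(-L/2,L/2]$. Identifying an edge with its indicator, define
\[
K_L(t,y)=Q\big(e(0,0),e(t,y)\big),\qquad\widetilde K_L(t,q)=\sum_yK_L(t,y)\cos(q\cdot y),
\]
where $q=(q_2,q_3)\in(2\pi/L)\Z^2$ modulo $2\pi$. The kernel $K_L$ is even in each of its three coordinates, and
\begin{equation}\label{K}
K_L(t,y)=-\beta^2\av{j_{e(0,0)}\,j_{e(t,y)}}\ \ \text{for }(t,y)\ne0,\qquad\Upsilon_L=\sum_{t,y}K_L(t,y).
\end{equation}

We shall see that the infinite volume limit of $K_L$ is absolutely summable and has sum zero. That alone does not exclude a contribution to $\Upsilon_L$ from distances of order $L$, where Theorem~\ref{thm:sum} gives no information on $G_{L,\beta}$. This contribution is controlled by Lemma~\ref{lem:tangent}, with the help of the following signs.

\subsection{Consequences of reflection positivity}

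\begin{lemma}\label{lem:RP}
For all $t$ and $q$,
\begin{equation}\label{RPsigns}
\widetilde K_L(t,q)\ge0\qquad\text{and}\qquad\Upsilon_L\le\sum_{t'}\widetilde K_L(t',q).
\end{equation}
\end{lemma}

\begin{proof}
For $t=0$ the first inequality follows from $Q\ge0$. For $t\ne0$ let $B_t=\sum_yj_{e(t,y)}\exp(iq\cdot y)$. The function $B_0$ is supported in a closed half of the torus for the reflection $x_1\mapsto t+1-x_1$. That reflection reverses the edges, and so it maps $B_0$ to $-B_t$. Hence $\widetilde K_L(t,q)=-\beta^2L^{-2}\av{\overline{B_0}B_t}\ge0$.

Next let $B'_s=\sum_{t,y_3}j_{e(t,(s,y_3))}\exp(iq_3y_3)$. The reflection $x_2\mapsto s-x_2$ maps $B'_0$ to $B'_s$, with no change of sign. Thus for $s\neq0$
\[
\sum_{t,y_3}K_L\big(t,(s,y_3)\big)\cos(q_3y_3)\le0 .
\]
It follows that $\sum_t\widetilde K_L(t,q)$ does not increase when $q_2$ is replaced by $0$. By symmetry the same holds for $q_3$, and at $q=0$ the sum is $\Upsilon_L$.
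\end{proof}

\subsection{The sum rule in infinite volume}

Fix $\beta<\beta_c$. From here on $L\to\infty$ along a subsequence on which $\Upsilon_L$ tends to its upper limit and the torus states converge weakly. Let $K$ be the pointwise limit of $K_L$.

\begin{lemma}\label{lem:sumrule}
The kernel $K$ is absolutely summable over $\Z^3$, and $\sum_yK(t,y)=0$ for every $t$. Moreover,
\begin{equation}\label{planetail}
\lim_{N\to\infty}\ \limsup_{L\to\infty}\sum_{|y|>N}|K_L(0,y)|=0 .
\end{equation}
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:fold} to the reflection $t\mapsto1-t$, for which the edges $e(0,y)$ are crossing. By its first statement $K_L(0,y)\le0$ for $y\ne0$, while $\sum_yK_L(0,y)=\widetilde K_L(0,0)\ge0$. Hence for every $N\ge0$
\begin{equation}\label{tail0}
\sum_{|y|>N}|K_L(0,y)|\le\sum_{|y|\le N}K_L(0,y).
\end{equation}
Taking $N=0$ shows that $\sum_y|K(0,y)|\le2\beta$.

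For $1\le t<L/2$, \eqref{foldbound} and translation invariance give
\[
\sum_y|K_L(t,y)|\le\beta\,G_{L,\beta}(2t\ue_1).
\]
Choose $\beta'\in(\beta,\beta_c)$. By Lemma~\ref{lem:bc} and Fatou's lemma,
\[
\sum_y|K(t,y)|\le\beta\,G_{\beta'}(2t\ue_1).
\]
Theorem~\ref{thm:sum} now shows that $K$ is absolutely summable.

For $t\ge1$ and $i=2,3$, let $K^i(t,y)$ be the limit of $Q(e(0,0),e)$, where $e$ is the edge from $(t,y)$ to $(t,y)+\ue_i$. Again by \eqref{foldbound}, $\sum_y|K^i(t,y)|\le\beta$. The identity $Q(\,\cdot\,,dh)=0$, with $h$ the indicator of the site $(t,y)$, becomes in the limit
\[
K(t-1,y)-K(t,y)=\sum_{i=2,3}\big[K^i(t,y)-K^i(t,y-\ue_i)\big].
\]
The right side sums to zero over $y$. So $\sum_yK(t,y)$ is the same for all $t\ge0$, and by evenness for all $t$. Being summable in $t$, it vanishes. The case $t=0$, together with \eqref{tail0}, yields \eqref{planetail}.
\end{proof}

\subsection{Return to the torus}

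\begin{proof}[Proof of \eqref{main-sub}]
We now fold along a plane which is parallel to the twist. Let $\Rf$ be the reflection $x_2\mapsto1-x_2$, and take $e=e(0,\ue_2)$ and $e'=e(t,\ue_2)$, with $|t|\ge2$. Then $\Rf e=e(0,0)$ and $\Rf e'=e(t,0)$, so that by \eqref{K}
\[
\beta^2\av{(j_e-j_{\Rf e})(j_{e'}-j_{\Rf e'})}=-2\big[K_L(t,0)-K_L(t,\ue_2)\big].
\]
For $u\in e$ and $v\in e'$, the crossing edges $f_u$ and $f_v$ are parallel to $\ue_2$, and $v-u=t'\ue_1$ with $t'\in\{t-1,t,t+1\}$. Exchanging the first two coordinates shows that $\beta^2\av{j_{f_u}j_{f_v}}=|K_L(0,t'\ue_2)|$. Therefore, by Lemma~\ref{lem:tangent} and \eqref{planetail}, the quantity
\[
\eta_{L,N}:=\sum_{|t|>N}\big[K_L(t,0)-K_L(t,\ue_2)\big]=\frac1{L^2}\sum_q(1-\cos q_2)\sum_{|t|>N}\widetilde K_L(t,q)
\]
satisfies
\begin{equation}\label{eta}
\lim_{N\to\infty}\ \limsup_{L\to\infty}\ \eta_{L,N}=0 .
\end{equation}

Fix $\varepsilon\in(0,1)$, and let $D_L$ be the set of momenta $q$ in the square $D=[\varepsilon,2\varepsilon]^2$. We average the second inequality in \eqref{RPsigns} over $D_L$. Since all the $\widetilde K_L(t,q)$ are non-negative, and $1-\cos q_2\ge1-\cos\varepsilon$ on $D$,
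\begin{equation}\label{split}
\Upsilon_L\le\frac1{|D_L|}\sum_{q\in D_L}\sum_{|t|\le N}\widetilde K_L(t,q)\ +\ \frac{L^2}{|D_L|}\,\frac{\eta_{L,N}}{1-\cos\varepsilon}.
\end{equation}

At fixed $t$, the positive measures $L^{-2}\sum_q\widetilde K_L(t,q)\delta_q$ have the Fourier coefficients $K_L(t,y)$. They therefore converge weakly to $\widetilde K(t,q)\,dq/(2\pi)^2$, where $\widetilde K(t,q)=\sum_yK(t,y)\cos(q\cdot y)$. The limit gives no mass to the boundary of $D$, and $|D_L|/L^2\to(\varepsilon/2\pi)^2$. Let $L\to\infty$ and then $N\to\infty$ in \eqref{split}. By \eqref{eta} and the absolute summability of $K$,
\[
\limsup_{L\to\infty}\Upsilon_L\le\frac1{\varepsilon^2}\int_D\ \sum_{t,y}K(t,y)\cos(q\cdot y)\,dq .
\]
By Lemma~\ref{lem:sumrule} the integrand is continuous and vanishes at $q=0$. Letting $\varepsilon\to0$, and recalling that $\Upsilon_L\ge0$, we get $\Upsilon_L\to0$. Finally, $0\le F_L(\varphi)\le\frac12\varphi^2L\,\Upsilon_L$ by Lemma~\ref{lem:quad}.
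\end{proof}

This completes the proof of Theorem~\ref{thm:main}. We close with two remarks on what remains open.

1) In this section the assumption $\beta<\beta_c$ entered only through the finiteness of $\sum_t\limsup_LG_{L,\beta}(2t\ue_1)$. The helicity modulus would thus vanish also at $\beta_c$ if the critical two point function of the periodic state were shown to decay as $|x|^{-1-\eta}$ with some $\eta>0$, as is expected. Theorem~\ref{thm:sum} does not reach that point, since its proof uses an interval of larger values of $\beta$.

2) Our results leave room for an interval below $\beta_c$ on which the correlations decay more slowly than exponentially. They show that such a phase, if it exists, has no stiffness, and that its vortex loops obey the perimeter law.

\appendix

\section{The Messager--Miracle-Sol\'e inequalities}\label{app:MMS}

The folding of Section~\ref{sec:fold} extends to reflections which also fix a set of sites $\V_0$. At those sites set $\theta_u=\alpha_u$ and $\gamma_u=0$. An edge within $\V_0$ contributes $\beta c_{uv}$ to the exponent, so \eqref{pos} and \eqref{Gfold} remain valid. Hence for $x,y\in\V_+\cup\V_0$
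\[
G(x,y)-G(x,\Rf y)=2\av{c_{xy}Y_xY_y}\ge0 .
\]
On the torus, the reflections $x_2\mapsto y_2-x_2$ and $x_3\mapsto y_3-x_3$ give the last inequality in \eqref{MMS}.

On $\Z^3$ the free state may be approached through domains which are symmetric under any given lattice reflection. The coordinate reflections show that $G_\beta(x)$ is non-increasing in each $|x_i|$. The diagonal reflections show that $G_\beta(x+\ue_i-\ue_k)\le G_\beta(x)$ for $x_i\ge x_k$. The other inequalities in \eqref{MMS} follow by iteration.

\section{Periodic and free boundary conditions}

Collected here are standard consequences of the infrared bound and of the comparison of states in~\cite{BFL77,MMP78}.

\begin{lemma}\label{lem:bc}\mbox{}
\begin{enumerate}
\item[i)] For all but countably many $\beta$, $G_{L,\beta}(x)\to G_\beta(x)$ for every $x$. Consequently, $\limsup_LG_{L,\beta}(x)\le G_{\beta'}(x)$ whenever $\beta<\beta'$.
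\item[ii)] The bound \eqref{chi} holds with an absolute constant.
\item[iii)] For every $\beta>0$, $\ \liminf_L\min_tG_{L,\beta}(t\ue_1)\ge M(\beta)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The box $\Lambda_{L/2}$ is obtained from $\T_L$ by deleting $3L^2$ edges. For both graphs $L^{-3}\log Z(0)$ converges to the same convex function $p(\beta)$. Let $\beta$ be a point of differentiability of $p$, so that the derivatives converge as well. On the torus this says that $G_{L,\beta}(\ue_1)\to p'(\beta)/3$. In the box each nearest neighbor correlation is at most $G_\beta(\ue_1)$, and so $p'(\beta)/3\le G_\beta(\ue_1)$.

Apply Lemma~\ref{lem:compare} with $a=0$, taking for $J$ the couplings of the torus and for $J'$ those of the box. For each fixed edge,
\[
0\le\Delta(e)\longrightarrow p'(\beta)/3-G_\beta(\ue_1)\le0 .
\]
Along a fixed path from $0$ to $x$ the correlations are bounded away from zero uniformly in $L$. Corollary~\ref{cor:path} then shows that the ratio of the two point functions of the box and of the torus tends to one. The second assertion follows by monotonicity in $\beta$.

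ii) By monotonicity it suffices to treat those $\beta\in(\beta_c/2,\beta_c)$ at which $G_{L,\beta}\to G_\beta$. The probability measures $\nu_L=L^{-3}\sum_k\widehat G_{L,\beta}(k)\delta_k$ then converge weakly to the spectral measure of $G_\beta$. Its atom at $k=0$ is $M(\beta)^2=0$, and by \eqref{IR} it has elsewhere a density bounded by $C|k|^{-2}$. The Fourier transform of $w_r$ is a product of Poisson kernels, bounded by $C\prod_ir/(1+r^2k_i^2)$ on $[-\pi,\pi]^3$. Hence
\[
\chi_r\le Cr^2\int_{\R^3}\frac{du}{|u|^2\prod_i(1+u_i^2)}\le Cr^2 .
\]

iii) By Ginibre's inequality, every pointwise limit of $G_{L,\beta}$ is at least $G_\beta\ge M(\beta)^2$. So every weak limit of $\nu_L$ has an atom of at least this size at $k=0$. By \eqref{IR}, $\nu_L(0<|k|<\varepsilon)\le C\varepsilon/\beta$ uniformly in $L$, and therefore $\liminf_L\nu_L(\{0\})\ge M(\beta)^2$. By \eqref{MMS} and \eqref{IR},
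\begin{align*}
G_{L,\beta}(t\ue_1)\ge\frac1{L^2}\sum_yG_{L,\beta}((t,y))&=\frac1{L^3}\sum_{k_1}\widehat G_{L,\beta}(k_1,0,0)\cos(k_1t)\\
&\ge\nu_L(\{0\})-\frac C{\beta L},
\end{align*}
uniformly in $t$.
\end{proof}

\end{document}
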